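\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{tw}{Theorem}[section]
\newtheorem{lem}[tw]{Lemma}
\newtheorem{cor}[tw]{Corollary}
\theoremstyle{definition}
\newtheorem{deft}[tw]{Definition}
\newtheorem{rem}[tw]{Remark}
\newtheorem{example}[tw]{Example}

\newcommand{\bc}{\mathbb C}
\newcommand{\br}{\mathbb R}
\newcommand{\alg}{\mathsf A}
\newcommand{\blg}{\mathsf B}
\newcommand{\dlg}{\mathsf D}
\newcommand{\Alg}{\mathcal A}
\newcommand{\Dlg}{\mathcal D}
\newcommand{\QG}{\mathbb G}
\newcommand{\Hil}{\mathsf H}
\newcommand{\Ind}{\mathcal I}
\newcommand{\Fil}{\mathcal K}
\newcommand{\cat}{\mathcal C}
\newcommand{\Av}{\mathcal E}
\newcommand{\Com}{\Delta}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\par\bigskip\noindent #1\par\nopagebreak\smallskip}
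\renewcommand{\theenumi}{\roman{enumi}}
\numberwithin{equation}{section}

\begin{document}

\title[Quantum symmetry groups]{Quantum symmetry groups of $C^*$-algebras with almost finite-dimensional filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quantum symmetry group, quantum isometry group, invariant state, equicontinuity, matrix convex set}
\subjclass[2020]{Primary 46L67, Secondary 46L89, 54E45}

\begin{abstract}
Banica and Skalski proved that a unital $C^*$-algebra with a faithful state and an orthogonal filtration by finite-dimensional subspaces has a quantum symmetry group. We remove the orthogonality and replace the subspaces by matrix convex sets which are only approximately finite-dimensional. No state is needed if the algebra is commutative, or if it is exact and one considers quantum groups of Kac type. It follows that every compact metric space has a quantum isometry group, which answers a question of Goswami. We also prove the conjecture of Chirvasitu that Lipschitz contractive quantum actions on compact metric spaces are isometric.
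\end{abstract}

\maketitle

\section{Introduction}

The isometries of a compact metric space form a compact group, by the Arzel\`a--Ascoli theorem. Invariant measures and finite-dimensional invariant spaces of functions come afterwards, as consequences of compactness. In the theory of quantum symmetries the order has so far been the opposite one. Wang showed in \cite{wa} that there is no universal compact quantum group acting on $M_n$ for $n\geq2$, but that there is one once a faithful state is fixed. Goswami's quantum isometry group of a noncommutative manifold (\cite{go1}) likewise starts from a volume functional and the eigenspaces of a Laplacian.

This method was put in a general form by Banica and Skalski. Theorem 2.7 of \cite{bs} concerns a unital $C^*$-algebra $\alg$ with a faithful state $\omega$ and a family of mutually $\omega$-orthogonal finite-dimensional subspaces, one of them $\bc1$, spanning a dense $^*$-subalgebra. It states that there is a universal compact quantum group acting on $\alg$ and preserving these subspaces. Thibault de Chanvalon (\cite{tc}) removed the assumption that the span is an algebra, and extended the result to Hilbert modules. In both papers the invariant scalar product and the invariant finite-dimensional subspaces are part of the data.

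A compact metric space comes with neither. Goswami asked in \cite{go2} whether such a space always has a quantum isometry group, and proved it for subsets of Euclidean spaces and some related metrics. The answer is also known to be positive for compact connected Riemannian manifolds and spaces with a uniformly distributed measure (\cite{cg}), and for countable spaces (\cite{ch2}). Chirvasitu and Goswami construct in \cite{cg} a universal quantum group preserving both the metric and a given measure, and point out that the difficulty is to find one measure preserved by all isometric actions. For quantum metric spaces, Quaegebeur and Sabbe (\cite{qs}) obtained an existence theorem in finite dimensions, again with a fixed state.

We show here that the invariant states and the invariant subspaces can both be constructed. Our filtrations are generating families of closed matrix convex sets, each uniformly approximable by finite-dimensional subspaces. The main result is as follows (see Theorem \ref{main} for the precise statement).

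\smallskip
\noindent\textbf{Theorem.} \emph{Let $\Fil$ be an almost finite-dimensional filtration of a unital $C^*$-algebra $\alg$.}
\begin{enumerate}
\item \emph{If $\alg$ is commutative, there is a universal compact quantum group acting on $\alg$ and preserving $\Fil$.}
\item \emph{If $\alg$ is exact, there is a universal compact quantum group of Kac type acting on $\alg$ and preserving $\Fil$.}
\item \emph{If $\omega$ is a faithful state on $\alg$, there is a universal compact quantum group acting on $\alg$ and preserving $\Fil$ and $\omega$, provided that $\omega$ is a trace or that $\Fil$ consists of finite-dimensional subspaces.}
\end{enumerate}

\smallskip
The theorem applies in particular to
\begin{itemize}
\item the orthogonal filtrations of \cite{bs}, and in fact all generating families of finite-dimensional subspaces;
\item Rieffel's quantum metric spaces coming from ergodic actions of compact groups;
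\item all compact metric spaces, which settles Goswami's question.
\end{itemize}
In (ii) neither exactness nor the Kac assumption can be dropped. One point remains open. If neither proviso in (iii) holds, we still construct a quantum group through which all the actions factor, but we only prove that it acts on a $C^*$-subalgebra which is dense in $\alg$ for the GNS norm.

The proof studies compositions of arbitrarily many actions, an idea of \cite{qs} also used in \cite{bs}. In the Kac case these compositions have contractive left inverses. Together with an $L^2$ form of Furstenberg's martingale argument for stationary measures (see \cite{fu}), this shows that stationary states are invariant. Finite-dimensional invariant subspaces are then obtained from compact operators, as in the classical Peter--Weyl theorem.

The paper is organised as follows. After fixing the conventions, we prove in Section 2 the main theorem and a quantum Arzel\`a--Ascoli theorem. Section 3 contains examples, and counterexamples explaining the hypotheses. In Section 4 we treat compact metric spaces. There we also prove that the isometric actions of \cite{go2} are exactly the Lipschitz contractive actions of \cite{li} and \cite{qs}, as conjectured in \cite{ch1}.

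\subsection{Preliminaries}

We write $\odot$ and $\ot$ for the algebraic and the spatial tensor product, and `ucp' for `unital completely positive'. Scalar products are linear on the right. A $C^*$-algebra $\alg$ is \emph{exact} if $\alg\ot-$ preserves short exact sequences. A set $\Sigma$ of states is \emph{faithful} if for each $x\neq0$ some $\omega\in\Sigma$ has $\omega(x^*x)>0$.

For a compact quantum group $\QG$ (\cite{wo}) we denote by $R(\QG)$ its Hopf $^*$-algebra, by $\kappa$ the antipode, by $h$ the Haar state and by $C_r(\QG)\subset B(L^2(\QG))$ the reduced $C^*$-algebra. We say that $\QG$ is of \emph{Kac type} if $\kappa^2=\id$. In that case $h$ is a trace and $\kappa$ extends to an $h$-preserving $^*$-antiautomorphism of $C_r(\QG)$.

An \emph{action} of $\QG$ on a unital $C^*$-algebra $\alg$ is a unital $^*$-homomorphism $\alpha:\alg\to\alg\ot C_r(\QG)$ such that $(\alpha\ot\id)\alpha=(\id\ot\Com)\alpha$ and $\alpha(\alg)(1\ot C_r(\QG))$ has dense linear span. Thus our actions are reduced, as in \cite{bs}. \emph{Unless stated otherwise they are assumed injective.} This is automatic if a faithful state is preserved, and also if $\alg$ is commutative (Lemma \ref{comm}).

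We use the following standard facts (\cite{po}, \cite{dc}). The spectral projections $P_u$, $u\in\mathrm{Irr}(\QG)$, are mutually orthogonal idempotents on $\alg$ of the form $(\id\ot h(b^*\,\cdot))\alpha$ with $b\in R(\QG)$. Their ranges span a dense $^*$-subalgebra, the \emph{core}, on which $\alpha$ is a counital coaction of $R(\QG)$. This much holds without injectivity. Injectivity implies that the $P_u$ separate the points of $\alg$. Consequently, if $V\subset\alg$ is finite-dimensional, then
\begin{equation}\label{fd}
(\id\ot h(b^*\,\cdot))\alpha(V)\subset V\ \text{ for all }b\in R(\QG)\quad\Longrightarrow\quad\alpha(V)\subset V\odot R(\QG),
\end{equation}
and such a $V$ lies in the core. The map $E=(\id\ot h)\alpha$ is a faithful conditional expectation, and a state $\omega$ is \emph{invariant}, that is $(\omega\ot\id)\alpha=\omega(\cdot)1$, if and only if $\omega E=\omega$. So the invariant states form a faithful set.

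If $\omega$ is invariant, with GNS space $\Hil$ and cyclic vector $\Omega$, then
\begin{equation}\label{U}
U(x\Omega\ot\xi)=\alpha(x)(\Omega\ot\xi),\qquad \Av(T)=(\id\ot h)(U(T\ot1)U^*)
\end{equation}
define a unitary representation $U$ of $\QG$ on $\Hil$ and a ucp projection $\Av$ of $B(\Hil)$ onto the intertwiners of $U$.

An action is \emph{faithful} if the coefficients of its core generate $R(\QG)$. Every action can be made faithful by passing to the Hopf $^*$-subalgebra they generate. A \emph{morphism} from $(\alpha,\QG)$ to $(\alpha',\QG')$ is a Hopf $^*$-algebra homomorphism $\pi:R(\QG')\to R(\QG)$ with $\alpha=(\id\ot\pi)\alpha'$ on the core of $\alpha'$. If one exists we say that $\alpha$ \emph{factors through} $\alpha'$.

\section{Quantum symmetry groups associated to almost finite-dimensional filtrations}

In this section we introduce the filtrations and prove the existence theorem. Recall (see \cite{ew}) that a \emph{closed matrix convex set} in $\alg$ is a sequence $K=(K_n)_{n\geq1}$ of norm closed sets $K_n\subset\alg\ot M_n$ such that $\sum_jv_j^*x_jv_j\in K_m$ whenever $x_j\in K_{n_j}$ and the finitely many scalar matrices $v_j\in M_{n_j,m}$ satisfy $\sum_jv_j^*v_j=1$. For a unital $C^*$-algebra $\dlg$ put
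\[K(\dlg)=\{z\in\alg\ot\dlg:(\id\ot\Psi)(z)\in K_m\text{ for all $m$ and all ucp maps }\Psi:\dlg\to M_m\}.\]
Then $K(M_n)=K_n$, and ucp maps $\dlg\to\dlg'$ send $K(\dlg)$ into $K(\dlg')$. By Arveson's extension theorem, $K(\dlg_0)=K(\dlg)\cap(\alg\ot\dlg_0)$ for unital inclusions $\dlg_0\subset\dlg$.

\begin{deft}
A closed matrix convex set $K$ is \emph{almost finite-dimensional} if for each $\epsilon>0$ there is a finite-dimensional subspace $W\subset\alg$ such that $\dist(z,W\odot\dlg)\leq\epsilon$ for all $\dlg$ and all $z\in K(\dlg)$. An \emph{almost finite-dimensional filtration} of $\alg$ is a family $\Fil$ of such sets for which $\bigcup_{K\in\Fil}K_1$ generates $\alg$ as a unital $C^*$-algebra.
\end{deft}

It suffices, for example, that for each $\epsilon>0$ some bounded finite rank map $F:\alg\to\alg$ satisfies $\|(F\ot\id)(x)-x\|\leq\epsilon$ for all $n$ and $x\in K_n$.

\begin{deft}
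An action $\alpha$ of $\QG$ \emph{preserves} $K$ if $(\alpha\ot\id)(K_n)\subset K(C_r(\QG)\ot M_n)$ for all $n$. We denote by $\cat_\Fil$ the category of actions preserving each $K\in\Fil$. Its full subcategories $\cat_\Fil^{\mathrm{Kac}}$ and $\cat_{\Fil,\omega}$ consist respectively of the actions of quantum groups of Kac type and of the actions preserving a given state $\omega$.
\end{deft}

We identify a finite-dimensional subspace $V\subset\alg$ with $K=(V\odot M_n)_{n\geq 1}$. Here $K(\dlg)=V\odot\dlg$, and preservation has the same meaning as in \cite{bs}, namely $\alpha(V)\subset V\odot C_r(\QG)$.

We need three lemmas.

\begin{lem}\label{conv}
Let $K$ be a closed matrix convex set in $\alg$.
\begin{enumerate}
\item Let $\dlg\subset B(L)$ be a unital inclusion and $(Q_\lambda)$ a net of finite rank projections increasing to $1$. If all the compressions of $z\in\alg\ot\dlg$ by $1\ot Q_\lambda$ belong to $K$, then $z\in K(\dlg)$.
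\item If $\alpha$ preserves $K$, then $(\alpha\ot\id)(K(\dlg))\subset K(C_r(\QG)\ot\dlg)$ for every $\dlg$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Completely positive maps $\dlg\to M_m$ correspond to positive functionals on $M_m(\dlg)$, and these are weak$^*$ limits of finite sums of vector functionals. So a ucp map $\Psi:\dlg\to M_m$ is a pointwise limit of maps $\Psi'=\sum_jv_j^*(\cdot)v_j$ with $v_j:\bc^m\to Q_\lambda L$. Conjugating by $\Psi'(1)^{-1/2}$ we may take these unital. The elements $(\id\ot\Psi')(z)$ then lie in $K_m$ and converge in norm to $(\id\ot\Psi)(z)$.

(ii) Apply (i) to projections $Q_\lambda\ot Q'_\mu$ on $L^2(\QG)\ot L$, compressing first the leg of $\dlg$.
\end{proof}

The next lemma is a version for actions of the well-known conditional expectation onto the range of the coproduct of a compact Kac algebra.

\begin{lem}\label{inv}
Let $\alpha$ be an action of a compact quantum group $\QG$ of Kac type. The formula
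\[\Lambda(x\ot b)=(\id\ot h)\big(\alpha(x)(1\ot\kappa(b))\big)\]
defines a ucp map $\Lambda:\alg\ot C_r(\QG)\to\alg$ with $\Lambda\alpha=\id$.
\end{lem}

\begin{proof}
Let $\omega$ be an invariant state, let $e,x,c$ lie in the core and let $b\in R(\QG)$. In Sweedler's notation, the invariance of $\omega$ and $\kappa^2=\id$ give
\[\omega(e_{(0)}xc_{(0)})\,\kappa(e_{(1)})\kappa(c_{(1)})
=\omega(e_{(0)}x_{(0)}c_{(0)})\,\kappa(e_{(2)})e_{(1)}x_{(1)}c_{(1)}\kappa(c_{(2)})
=\omega(ex_{(0)}c)\,x_{(1)}.\]
Multiply by $\kappa(b)$ and apply the $\kappa$-invariant trace $h$. This yields
\[(\omega\ot h)\big(\alpha(e)(x\ot b)\alpha(c)\big)=\omega\big(e\Lambda(x\ot b)c\big).\]
Thus, in the GNS representation of $\omega$, the map $\Lambda$ is the compression by the isometry $\xi\mapsto U(\xi\ot\Omega_h)$, where $\Omega_h$ is the cyclic vector of $h$. These representations are jointly faithful, so $\Lambda$ is ucp. On the core $\Lambda\alpha(x)=x_{(0)}h(x_{(1)}\kappa(x_{(2)}))=x$.
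\end{proof}

The first assertion of the following lemma is known (\cite{hu}). For commutative $\alg$ the second was known for isometric actions (\cite{ch1}) and for smooth ones (\cite{gj}).

\begin{lem}\label{comm}
Let $\alpha$ be a faithful action of $\QG$ on $\alg$, not assumed injective. If $\alg$ is commutative, or if $\alpha$ preserves a faithful trace, then $\QG$ is of Kac type and $\alpha$ is injective.
\end{lem}

\begin{proof}
Let $V$ be a finite-dimensional subcomodule of the core. In both cases some invariant trace is faithful on $V$; in the commutative case this is because $E$ is faithful on the core. The adjoints of an orthonormal basis of $V$ are again orthonormal, so the corresponding representation $u$ and its conjugate $\bar u$ are both unitary. Hence $\kappa^2$ fixes the entries of $u$, and $\QG$ is of Kac type.

Injectivity is clear if a faithful state is preserved. Let $\alg$ be commutative and let $\chi$ be a character of $\alg$. Left multiplication by $(\chi\ot\id)\alpha(x)$ and right multiplication by $\kappa(b)$ give commuting representations of $\alg$ and $C_r(\QG)$ on $L^2(\QG)$. As $\alg$ is nuclear, they define a representation of $\alg\ot C_r(\QG)$, of which $\chi\Lambda$ is a vector state. So $\Lambda$ is contractive, and $\Lambda\alpha=\id$ extends from the core to $\alg$.
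\end{proof}

We can now state the main result.

\begin{tw}\label{main}
Let $\Fil$ be an almost finite-dimensional filtration of a unital $C^*$-algebra $\alg$.
\begin{enumerate}
\item If $\alg$ is commutative, then $\cat_\Fil$ has a final object.
\item If $\alg$ is exact, then $\cat_\Fil^{\mathrm{Kac}}$ has a final object.
\item Let $\omega$ be a faithful state on $\alg$. There are a unital $C^*$-subalgebra $\alg_0\subset\alg$, dense in the GNS norm of $\omega$, and an $\omega$-preserving action $(\alpha_u,\QG_u)$ on $\alg_0$, such that every object of $\cat_{\Fil,\omega}$ restricts to $\alg_0$ and there factors uniquely through $\alpha_u$. If $\omega$ is a trace, or if the finite-dimensional subspaces belonging to $\Fil$ generate $\alg$, then $\alg_0=\alg$ and $(\alpha_u,\QG_u)$ is a final object of $\cat_{\Fil,\omega}$.
\end{enumerate}
In each case the universal action is faithful.
\end{tw}

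\begin{proof}
Making an action faithful does not take it out of any of these categories, and the isomorphism classes of faithful actions on $\alg$ form a set. Let $(\alpha_i,\QG_i)_{i\in\Ind}$ represent the faithful objects of the category under consideration. The proof has six steps.

\step{I}
We first introduce compositions of the actions, and means for averaging over them.

For a finite word $w=i_1\cdots i_n$ in $\Ind$ put
\[\blg_w=C_r(\QG_{i_1})\ot\cdots\ot C_r(\QG_{i_n}),\qquad h_w=h_{i_1}\ot\cdots\ot h_{i_n},\qquad\|b\|_2=h_w(b^*b)^{1/2}.\]
Define $\alpha_w:\alg\to\alg\ot\blg_w$ by $\alpha_\emptyset=\id$ and $\alpha_{vw}=(\alpha_v\ot\id)\alpha_w$. We call the family $(\alpha_i)$ \emph{equicontinuous} if for all $a\in\alg$ and $\epsilon>0$ there is a finite-dimensional $W\subset\alg$ such that
\begin{equation}\label{equi}
\dist(\alpha_w(a),W\odot\blg_w)<\epsilon\quad\text{for all words }w.
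\end{equation}
The elements $a$ admitting such approximations form a unital $C^*$-subalgebra of $\alg$. If $K\in\Fil$ and $a\in K_1$, then $\alpha_w(a)\in K(\blg_w)$ by Lemma \ref{conv}, so $a$ lies in this subalgebra. Our family is therefore equicontinuous. Steps II--V make no other use of $\Fil$.

The coefficients of the approximants in \eqref{equi} with respect to a basis of $W$ are bounded uniformly in $w$. Rescaling the basis, we obtain $x_1,\dots,x_N\in\alg$ and contractions $b_k^w\in\blg_w$ with
\begin{equation}\label{equi2}
\Big\|\alpha_w(a)-\sum_{k=1}^Nx_k\ot b_k^w\Big\|<\epsilon\quad\text{for all }w.
\end{equation}
Let $\blg_\infty=\prod_w\blg_w$ be the $C^*$-algebra of bounded families. As $\alg\ot\blg_\infty$ embeds in $\prod_w\alg\ot\blg_w$, it follows that $\alpha_\infty(a)=(\alpha_w(a))_w$ defines a $^*$-homomorphism $\alpha_\infty:\alg\to\alg\ot\blg_\infty$.

Fix a free ultrafilter on $\mathbb N$, and an ultrafilter on the set of finite nonempty $J\subset\Ind$ which contains all the sets $\{J:J\supset J_0\}$. If $F$ is a function on words with relatively compact range in a Banach space, take limits along these ultrafilters to define
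\[m_J(F)=\lim_n\frac1n\sum_{k=1}^n\frac1{|J|^k}\sum_{w\in J^k}F(w),\qquad m(F)=\lim_Jm_J(F).\]
We also write $m(F(w))$, with $w$ as the variable. Clearly
\begin{equation}\label{shift}
m_J(F(w))=\frac1{|J|}\sum_{i\in J}m_J(F(iw)).
\end{equation}

\step{II}
Suppose that all $\QG_i$ are of Kac type. We show that if $m'$ is $m$ or one of the $m_J$, then for $f\in\alg^*$
\begin{equation}\label{distal}
m'\big(\|(f\ot\id)\alpha_w(x)\|_2^2\big)=0\ \text{ for all }x\in\alg\quad\Longrightarrow\quad f=0.
\end{equation}

Let $\Lambda_i$ be given by Lemma \ref{inv}, and put $\Lambda_\emptyset=\id$ and $\Lambda_{iw}=\Lambda_w(\Lambda_i\ot\id)$. Each $\Lambda_w:\alg\ot\blg_w\to\alg$ is a ucp left inverse of $\alpha_w$. By induction,
\begin{equation}\label{Lw}
\Lambda_w(x\ot b)=(\id\ot h_{\bar w})\big(\alpha_{\bar w}(x)(1\ot\kappa_w(b))\big).
\end{equation}
Here $\bar w$ is the reversed word, and $\kappa_w:\blg_w\to\blg_{\bar w}$ is the trace preserving $^*$-anti-isomorphism which reverses the legs and applies the antipode to each. Apply $f\Lambda_{\bar w}$ to the approximation \eqref{equi2} for the word $\bar w$. By \eqref{Lw} and the Cauchy--Schwarz inequality,
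\[|f(a)|\leq\epsilon\|f\|+\sum_{k=1}^N\|(f\ot\id)\alpha_w(x_k)\|_2\quad\text{for all }w.\]
The $x_k$ do not depend on $w$. Under the hypothesis of \eqref{distal}, applying $m'$ thus gives $|f(a)|\leq\epsilon\|f\|$. As $a$ and $\epsilon$ are arbitrary, $f=0$.

\step{III}
Let $\Sigma$ be the weak$^*$ closed convex set of states invariant under every $\alpha_i$. We show that $\Sigma$ is faithful if $\alg$ is exact and all $\QG_i$ are of Kac type.

Fix $J$ and put $\psi=|J|^{-1}\sum_{i\in J}E_i$. We claim that a state $\sigma$ with $\sigma\psi=\sigma$ is invariant under each $\alpha_i$, $i\in J$. Put $f_i=\sigma E_i-\sigma$, so that $\sum_{i\in J}f_i=0$. For $x\in\alg$ let $X_w=(\sigma\ot\id)\alpha_w(x)$. Then
\[(h_i\ot\id)(X_{iw})=X_w+(f_i\ot\id)\alpha_w(x).\]
The map $h_i\ot\id$ contracts $\|\cdot\|_2$, and the cross terms cancel on summing over $i$. Hence
\[\|X_w\|_2^2+\frac1{|J|}\sum_{i\in J}\|(f_i\ot\id)\alpha_w(x)\|_2^2\leq\frac1{|J|}\sum_{i\in J}\|X_{iw}\|_2^2.\]
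Applying $m_J$ and using \eqref{shift} we get $m_J(\|(f_i\ot\id)\alpha_w(x)\|_2^2)=0$. By \eqref{distal} $f_i=0$, as claimed.

Let $\rho$ be any state on $\alg$. The state $x\mapsto m_J((\rho\ot h_w)\alpha_w(x))$ is a weak$^*$ limit point of the Ces\`aro means of $\rho\psi^k$, so by the claim it is invariant under $\alpha_i$ for $i\in J$. Passing to the limit in $J$, we find that
\[(\rho\ot\tau)\alpha_\infty\in\Sigma,\qquad\text{where }\tau(b)=m\big(h_w(b(w))\big),\quad b\in\blg_\infty.\]
The state $\tau$ is a trace, so $\mathsf N=\{b:\tau(b^*b)=0\}$ is a closed ideal, and $\tau$ induces a faithful state on $\blg_\infty/\mathsf N$.

Suppose that all states in $\Sigma$ vanish on $y^*y$. Then $(\id\ot\tau)\alpha_\infty(y^*y)=0$, so the image of $\alpha_\infty(y)$ in $\alg\ot(\blg_\infty/\mathsf N)$ is zero. By exactness $\alpha_\infty(y)\in\alg\ot\mathsf N$. Approximate it within $\epsilon$ by a finite sum $\sum_ky_k\ot c_k$ with $c_k\in\mathsf N$. Applying $\Lambda_w$ to the $w$-th component and using \eqref{Lw} gives
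\[\|y\|\leq\epsilon+\sum_k\|y_k\|\,\|c_k(w)\|_2\quad\text{for all }w.\]
Since $m(\|c_k(w)\|_2)\leq\tau(c_k^*c_k)^{1/2}=0$, we obtain $\|y\|\leq\epsilon$. So $y=0$.

\step{IV}
In this step and the next we assume only that the family is equicontinuous and that $\Sigma$ is faithful. We now produce finite-dimensional invariant subspaces.

Call a finite-dimensional $V\subset\alg$ \emph{jointly invariant} if $\alpha_i(V)\subset V\odot R(\QG_i)$ for all $i$. Sums, products and adjoints of such spaces are jointly invariant, so their union $\Alg$ is a unital $^*$-algebra. Let $\alg_0$ be its closure. We prove that
\begin{equation}\label{PW}
m\big(\|(f\ot\id)\alpha_w(a)\|_2^2\big)=0\quad\text{if }a\in\alg,\ f\in\alg^*,\ f|_{\alg_0}=0.
\end{equation}

Fix $a$, and let $Y$ be the closed span of the elements $(\id\ot\varphi)\alpha_w(a)$, with $w$ a word and $\varphi\in\blg_w^*$. This space is invariant under all maps $(\id\ot\varphi)\alpha_i$, and it is separable by \eqref{equi}. So $Y\setminus\{0\}$ is covered by countably many of the open sets $\{y:\sigma(y^*y)>0\}$, $\sigma\in\Sigma$. Taking a convex series we find a single $\sigma\in\Sigma$ such that, in its GNS space $\Hil$, the map $y\mapsto y\Omega$ is injective on $Y$. Let $U_i$ and $\Av_i$ be given by \eqref{U} for this state.

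Put
\[p_w=(\id\ot\id\ot h_w)\big(\alpha_w(a)_{13}\,\alpha_w(a^*)_{23}\big)\in\alg\ot\alg.\]
By \eqref{equi2} the $p_w$ form a relatively compact set, so $p=m(p_w)$ is defined. For $q\in\alg\ot\alg$ define bounded maps $\Theta(q):\Hil\to\alg$ and $T(q):\Hil\to\Hil$ by
\[\Theta(q)\eta=(\id\ot\langle\Omega,(\cdot)\eta\rangle)(q),\qquad T(q)\eta=(\Theta(q)\eta)\Omega.\]
Both depend contractively on $q$. As $T(x\ot y^*)=|x\Omega\rangle\langle y\Omega|$, every $T(q)$ is compact. The range of each $\Theta(p_w)$ lies in $Y$, and hence so does that of $\Theta(p)$. Moreover \eqref{U} gives
\[T(p_w)=\Av_{i_1}\cdots\Av_{i_n}\big(|a\Omega\rangle\langle a\Omega|\big),\qquad w=i_1\cdots i_n.\]
By \eqref{shift}, $T_J=T(m_J(p_w))$ is a positive compact operator with $T_J=|J|^{-1}\sum_{i\in J}\Av_i(T_J)$.

We claim that $T_J$ intertwines $U_i$ for $i\in J$. Assume $T_J\neq0$, let $\Hil'$ be its eigenspace for the eigenvalue $\|T_J\|$, and let $\xi\in\Hil'$ be a unit vector. With $\zeta_i=U_i^*(\xi\ot\Omega_{h_i})$ we have
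\[\|T_J\|=\frac1{|J|}\sum_{i\in J}\langle\zeta_i,(T_J\ot1)\zeta_i\rangle,\]
which forces $\zeta_i\in\Hil'\ot L^2(\QG_i)$. So $\Hil'$ is invariant under the operators $(\id\ot h_i(b^*\,\cdot))(U_i^*)$, $b\in R(\QG_i)$. By the orthogonality relations these form a $^*$-algebra whose commutant consists of the intertwiners of $U_i$. Hence the projection $Q$ onto $\Hil'$ is an intertwiner. The operator $T_J-\|T_J\|Q$ satisfies the same hypotheses as $T_J$, and iterating proves the claim.

It follows that the positive compact operator $T(p)=\lim_JT_J$ intertwines every $U_i$. Let $\Hil_\lambda$ be its eigenspace for an eigenvalue $\lambda>0$, and put $V_\lambda=\Theta(p)\Hil_\lambda\subset Y$. Then $V_\lambda$ is finite-dimensional and $V_\lambda\Omega=\Hil_\lambda$. For $v\in V_\lambda$ and $b\in R(\QG_i)$ the element $v'=(\id\ot h_i(b^*\,\cdot))\alpha_i(v)$ belongs to $Y$, and $v'\Omega\in\Hil_\lambda$. Thus $v'\in V_\lambda$, and $V_\lambda$ is jointly invariant by \eqref{fd}. Also, $\Theta(p)$ vanishes on the kernel of $T(p)$, by the choice of $\sigma$. The spectral theorem now gives $\Theta(p)\Hil\subset\alg_0$.

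Let $f$ vanish on $\alg_0$. Put $b_w=(f\ot\id)\alpha_w(a)$ and
\[y=((f\ot\id)(p))^*=m\Big((\id\ot h_w)\big(\alpha_w(a)(1\ot b_w^*)\big)\Big)\in Y.\]
For all $\eta\in\Hil$ we have $\langle y\Omega,\eta\rangle=f(\Theta(p)\eta)=0$. Hence $y=0$, and $m(h_w(b_wb_w^*))=f(y)=0$. Applying this to $a^*$ and to the functional $x\mapsto\overline{f(x^*)}$ gives \eqref{PW}.

\step{V}
Next we construct a quantum group acting on $\alg_0$ through which all the $\alpha_i$ factor.

For a jointly invariant $V$ choose a state in $\Sigma$ faithful on $V$, and a corresponding orthonormal basis $(e_k)$. Write $\alpha_\infty(e_l)=\sum_ke_k\ot u_{kl}$ with $u_{kl}\in\blg_\infty$. For $i\in\Ind$ the matrix $u(i)$ is an invertible representation of $\QG_i$, and it is isometric since the state is invariant. So it is unitary. Each $u(w)$ is a product of such matrices placed in different legs, hence $u$ is unitary.

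Let $\Dlg\subset\blg_\infty$ be the algebra generated by the entries of all these matrices, and let $\dlg$ be its closure. Since $V^*$ is jointly invariant whenever $V$ is, $\Dlg$ is a unital $^*$-algebra. Consider the $^*$-homomorphism
\[\Com:\blg_\infty\to\prod_{v,w}\blg_v\ot\blg_w\supset\blg_\infty\ot\blg_\infty,\qquad\Com(b)(v,w)=b(vw).\]
It satisfies $\Com(u_{kl})=\sum_ju_{kj}\ot u_{jl}$, so it restricts to a coassociative map $\dlg\to\dlg\ot\dlg$. The elements $b\in\Dlg$ with $b\ot1\in\mathrm{Lin}\,\Com(\Dlg)(1\ot\Dlg)$ form an algebra, which contains the generators because $\sum_j\Com(u_{kj})(1\ot u_{lj}^*)=u_{kl}\ot1$. The other cancellation rule follows in the same way. Thus $(\dlg,\Com)$ defines a compact quantum group $\QG_u$, with $R(\QG_u)=\Dlg$.

The restriction of $\alpha_\infty$ to $\Alg$ is a coaction of $\Dlg$ preserving each $\sigma\in\Sigma$. Formula \eqref{U} implements it by a unitary on the tensor product of the GNS space of $\sigma|_{\alg_0}$ with $L^2(\QG_u)$. As $\Sigma$ is faithful, the coaction extends to an injective action $\alpha_u:\alg_0\to\alg_0\ot C_r(\QG_u)$. This action is faithful by construction.

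Let $\pi_w(b)=b(w)$ for $b\in\Dlg$. Checking on generators, we see that $\pi_i:R(\QG_u)\to R(\QG_i)$ is a Hopf $^*$-algebra homomorphism and that $\alpha_i=(\id\ot\pi_i)\alpha_u$ on $\Alg$. This identity extends by continuity to each spectral subspace of $\alpha_u$. So $\pi_i$ is a morphism, and it is the only one as $\alpha_u$ is faithful.

If all $\QG_i$ are of Kac type, so is $\QG_u$. Indeed, $\pi_w$ is an iterated coproduct followed by $\pi_{i_1}\ot\cdots\ot\pi_{i_n}$, so $\pi_w\kappa^2=\pi_w$, and the $\pi_w$ are jointly injective.

\step{VI}
It remains to compare $\alg_0$ with $\alg$ and to check that $\Fil$ is preserved.

The set $\Sigma$ is faithful in all three cases. In (i) and (ii) this follows from Lemma \ref{comm} and Step III, and in (iii) it holds because $\omega\in\Sigma$. So Steps IV and V apply.

If all $\QG_i$ are of Kac type, then \eqref{PW}, \eqref{distal} and the Hahn--Banach theorem give $\alg_0=\alg$. This covers (i), (ii) and, by Lemma \ref{comm}, the tracial case of (iii). Finite-dimensional subspaces belonging to $\Fil$ are jointly invariant by \eqref{fd}, so $\alg_0=\alg$ also when they generate $\alg$.

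For the general case of (iii), let $Q$ be the projection onto $(\alg_0\Omega)^\perp$ in the GNS space of $\omega$. It intertwines all the representations \eqref{U}. Given $a$ and $\epsilon$ take $W$ as in \eqref{equi}, choose an orthonormal basis $(\eta_j)$ of $QW\Omega$ and put $f_j(x)=\langle\eta_j,x\Omega\rangle$. For every $w$,
\[\|Qa\Omega\|^2=\|(Q\ot1)\alpha_w(a)(\Omega\ot\Omega_{h_w})\|^2\leq\epsilon^2+\sum_j\|(f_j\ot\id)\alpha_w(a)\|_2^2.\]
The $f_j$ vanish on $\alg_0$, so \eqref{PW} gives $\|Qa\Omega\|\leq\epsilon$. Thus $Q=0$.

Finally suppose that $\alg_0=\alg$. Then $\alpha_\infty(\alg)\subset\alg\ot\dlg$, and $\alpha_u$ is obtained from $\alpha_\infty$ by the quotient map $\dlg\to C_r(\QG_u)$. Let $K\in\Fil$ and $x\in K_n$. By Lemma \ref{conv}(ii), $(\alpha_w\ot\id)(x)\in K(\blg_w\ot M_n)$ for all $w$. Lemma \ref{conv}(i), applied to a direct sum of faithful representations of the $\blg_w\ot M_n$ and to block diagonal projections, gives $(\alpha_\infty\ot\id)(x)\in K(\dlg\ot M_n)$. Hence $\alpha_u$ preserves $K$. So $(\alpha_u,\QG_u)$ belongs to the category in question, and by Step V it is final.
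\end{proof}

The proof also yields a quantum Arzel\`a--Ascoli theorem, which does not mention filtrations.

\begin{cor}\label{AA}
Consider a family of actions of compact quantum groups of Kac type on a unital $C^*$-algebra $\alg$. These actions all factor through a single compact quantum group action on $\alg$ if and only if the family is equicontinuous and its common invariant states form a faithful set. If $\alg$ is exact, the second condition follows from the first.
\end{cor}

\begin{proof}
Suppose that all the actions factor through $\alpha$. Then the elements of the core of $\alpha$ lie in jointly invariant subspaces, which gives equicontinuity. Moreover each $\alpha$-invariant state is invariant for the whole family. The converse and the last assertion follow from Steps II--V.
\end{proof}

\begin{rem}
We do not know whether $\alg_0=\alg$ always holds in Theorem \ref{main}(iii). It does if and only if $\cat_{\Fil,\omega}$ has a final object. What is missing is a substitute for Lemma \ref{inv} outside the Kac case. A similar obstacle appears in Section 5.1 of \cite{da}.
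\end{rem}

\section{Examples and the role of the hypotheses}

We now describe two classes of filtrations, and then show that three natural strengthenings of Theorem \ref{main} are false.

\subsection{Finite-dimensional subspaces}
An action preserving an orthogonal filtration preserves its state. So Theorem \ref{main}(iii) contains Theorem 2.7 of \cite{bs}, together with the $C^*$-algebra version of the theorem in \cite{tc}. The subspaces may now be in any position and need only generate the algebra. By part (i), for instance, every compact $X\subset\br^n$ has a universal compact quantum group of affine symmetries: take for $\Fil$ the single space of affine functions on $X$.

\subsection{Quantum metric spaces}
Let $\gamma$ be an ergodic action of a compact group $G$ on $\alg$, and let $\ell$ be a continuous length function on $G$. The matricial unit ball of Rieffel's Lip-norm (\cite{ri}) is
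\[K_n=\{x\in\alg\ot M_n:\|(\gamma_g\ot\id)(x)-x\|\leq\ell(g)\text{ for all }g\in G\},\]
and $K_1$ spans a dense subspace. By \cite{hls} the spectral subspaces are finite-dimensional, $\alg$ is nuclear, and the invariant state is a faithful trace. Choose a nonnegative $k\in R(G)$ with $\int k=1$ and $\int k\ell\leq\epsilon$. The finite rank map $F=\int k(g)\gamma_g\,dg$ moves elements of $K_n$ by at most $\epsilon$. Hence parts (ii) and (iii) of Theorem \ref{main} apply to $\Fil=\{K\}$.

\subsection{Counterexamples}
The Kac assumption in Theorem \ref{main}(ii) cannot be omitted, as Wang's example $\alg=M_n$, $\Fil=\{M_n\}$ shows (\cite{wa}, Theorem 6.1). Nor can exactness, as long as actions are required to be injective.

\begin{example}
Let $\alg$ be the full group $C^*$-algebra $C^*(\mathbb F_2)$, and let $\Fil$ consist of the span of the two generators. Each finite quotient $q:\mathbb F_2\to\Gamma$ gives an action $g\mapsto g\ot q(g)$ of $\widehat\Gamma$, which belongs to $\cat_\Fil^{\mathrm{Kac}}$. By residual finiteness, the only state invariant under all these actions is the canonical trace. It is not faithful, since $\mathbb F_2$ is not amenable. By Corollary \ref{AA} there is no final object.
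\end{example}

The matrix levels are needed as well. Say that $\alpha$ \emph{weakly preserves} a convex set $O\subset\alg$ if $(\id\ot\varphi)\alpha(O)\subset O$ for all states $\varphi$. This is the kind of condition used in \cite{li} and \cite{qs}. The following example rests on the quantum violation of the Clauser--Horne--Shimony--Holt inequality.

\begin{example}
Recall that $O_2^+$ is coamenable (\cite{ba}), and hence so are its quantum subgroups (\cite{to}). Let $\alg\subset C(O_2^+)$ be generated by the first row $x_1,x_2$ of the fundamental matrix, and let $\omega$ be the Haar trace. Identify $\br x_1+\br x_2$ with $\br^2$, and let $O$ be the regular octagon centred at $0$ with a vertex at $x_1$.

Let $g_1,g_2$ be the generators of $D_\infty=\mathbb Z_2\star\mathbb Z_2$. Let $P_1,P_2$ be the projections onto the coordinate axes, and $Q_1,Q_2$ those onto $\br(1,1)$ and $\br(1,-1)$. The matrices $\sum_aP_a\ot g_a$ and $\sum_bQ_b\ot g_b$ give two embeddings $\widehat{D_\infty}\subset O_2^+$, and so two $\omega$-preserving actions $\alpha_1,\alpha_2$ on $\alg$. Their slices by states act on $\br^2$ as convex combinations of symmetries of $O$. Thus both weakly preserve $O$.

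Put $c=\cos\frac\pi8$ and $s=\sin\frac\pi8$. Represent $g_1,g_2$ by the Pauli matrices $Z,X$ in a first leg, and by $cZ+sX$, $cZ-sX$ in a second. The standard maximally entangled vector gives a state $\varphi$ with
\[\varphi(g_1\ot g_1)=\varphi(g_1\ot g_2)=c,\qquad\varphi(g_2\ot g_1)=-\varphi(g_2\ot g_2)=s.\]
Therefore
\[(\id\ot\varphi)(\alpha_1\ot\id)\alpha_2(x_1)=\sum_{a,b}\varphi(g_a\ot g_b)P_aQ_bx_1=cx_1+sx_2\notin O.\]

Suppose that $(\alpha,\QG)$ preserves $\omega$, weakly preserves $O$, and receives morphisms $\pi_1,\pi_2$ from $\alpha_1,\alpha_2$. We may take it faithful. It preserves the span of $x_1,x_2$, so $\QG\subset O_2^+$ and $\QG$ is coamenable. Then $\varphi(\pi_1\ot\pi_2)\Com$ is a state on $C_r(\QG)$ whose slice takes $x_1$ out of $O$, a contradiction. So the $\omega$-preserving actions which weakly preserve $O$ have no final object.
\end{example}

\section{The quantum isometry group of a compact metric space}

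In this section we show that the isometric actions on a compact metric space $(X,d)$ are those which preserve a certain filtration. Write $d_x=d(x,\cdot)$, and for an action $\alpha$ on $C(X)$ put $\alpha_x(f)=\alpha(f)(x)$. Making the action faithful, we may assume by Lemma \ref{comm} that the quantum group is of Kac type.

\begin{deft}
An action $\alpha$ of $\QG$ on $C(X)$ is \emph{isometric} (\cite{go2}) if
\[\alpha_x(d_y)=\kappa(\alpha_y(d_x)),\qquad x,y\in X.\]
It is \emph{Lipschitz contractive} (\cite{li}, \cite{qs}) if the maps $(\id\ot\varphi)\alpha$, for $\varphi$ a state, do not increase Lipschitz constants. Equivalently, $\|\alpha_x(f)-\alpha_y(f)\|\leq d(x,y)$ for all real $1$-Lipschitz $f$ and all $x,y\in X$.
\end{deft}

The two notions agree for finite spaces (\cite{qs}). Chirvasitu proved in \cite{ch1} that the first always implies the second, and conjectured the converse.

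For $r\geq0$, call two unital $^*$-homomorphisms $\sigma,\sigma'$ from $C(X)$ into the same $C^*$-algebra \emph{$r$-close} if $\sigma(f)\sigma'(g)=0$ whenever $\dist(\supp f,\supp g)>r$. Let $K^d_n$ be the set of selfadjoint $F\in C(X)\ot M_n$ such that
\begin{equation}\label{Kd}
\|(\sigma\ot\id)(F)-(\sigma'\ot\id)(F)\|\leq r\quad\text{for all $r$ and all $r$-close pairs }\sigma,\sigma'.
\end{equation}
This definition is in the spirit of the Lipschitz conditions in \cite{kw}. It gives a closed matrix convex set, and $K^d(\dlg)$ consists of the selfadjoint $F\in C(X)\ot\dlg$ satisfying \eqref{Kd}. By a \emph{$\delta$-partition} we mean a finite continuous partition of unity $(e_j)$, together with points $x_j$ such that $d_{x_j}\leq\delta$ on $\supp e_j$.

\begin{lem}\label{Kdlem}
The set $K_1^d$ consists of the real $1$-Lipschitz functions, and $\{K^d\}$ is an almost finite-dimensional filtration of $C(X)$.
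\end{lem}

\begin{proof}
The evaluations at $x$ and $y$ are $d(x,y)$-close, so each $F\in K^d(\dlg)$ is a $1$-Lipschitz function $X\to\dlg$. For a $\delta$-partition it is therefore within $\delta$ of $\sum_je_j\ot F(x_j)$. So $K^d$ is almost finite-dimensional.

Let $f$ be real and $1$-Lipschitz, let $\sigma,\sigma'$ be $r$-close, and put $a=\sigma(f)$, $a'=\sigma'(f)$. If $\phi,\chi$ are continuous functions on $\br$ with supports at distance greater than $r$, then $\phi(a)\chi(a')=0$. In a faithful representation this gives $1_{(t,\infty)}(a)\leq1_{[t,\infty)}(a'+r)$ for all $t$. Integrating over $t\geq-\|f\|$ we obtain $a\leq a'+r$, and by symmetry $\|a-a'\|\leq r$. Thus $f\in K_1^d$. These functions generate $C(X)$.
\end{proof}

Let $\alpha$ be an action of Kac type on $C(X)$. The left and right multiplications on $L^2(\QG)$ commute, so
\[\nu_{x,y}(f\ot g)=h(\alpha_x(f)\alpha_y(g))\]
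defines a probability measure $\nu_{x,y}$ on $X\times X$. Put $\Phi(F)(x,y)=\nu_{x,y}(F)$. Then $\Phi$ is a unital positive map on $C(X\times X)$. Composing a faithful state with $E$ gives an invariant probability measure $\mu$ of full support, and $\Phi$ preserves $\mu\ot\mu$. Consequently
\begin{equation}\label{eqint}
\Phi(F)\leq F\ \text{ or }\ \Phi(F)\geq F\quad\Longrightarrow\quad\Phi(F)=F.
\end{equation}

\begin{tw}\label{equiv}
For a faithful action $\alpha$ on $C(X)$ the following are equivalent:
\begin{enumerate}
\item $\alpha$ is isometric;
\item $\Phi(d)=d$;
\item $\alpha$ preserves $K^d$;
\item $\alpha$ is Lipschitz contractive.
\end{enumerate}
\end{tw}

\begin{proof}
(i)$\Longleftrightarrow$(ii) This is close to the reformulation in Section 3 of \cite{go2}. Let $T_F$ be the integral operator on $L^2(X,\mu)$ with kernel $F$. Checking on elementary tensors, we see that $\Av(T_F)=T_{\Phi(F)}$. So (ii) says that $T_d$ is an intertwiner, that is
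\[\int g(y)\alpha_x(d_y)\,d\mu(y)=\int d_x(y)\alpha_y(g)\,d\mu(y),\qquad x\in X,\ g\in C(X).\]
The first display in the proof of Lemma \ref{inv}, taken with $c=1$ and extended by continuity, shows that the right hand side equals $\int g(y)\kappa(\alpha_y(d_x))\,d\mu(y)$. As $\mu$ has full support, the condition is equivalent to (i).

(ii)$\Longrightarrow$(iii) We have $\Phi(d^2)\geq\Phi(d)^2=d^2$, so $\Phi(d^2)=d^2$ by \eqref{eqint}. Thus $d$ has variance zero for $\nu_{x,y}$, and equals $d(x,y)$ almost everywhere. Since $\|\alpha_x(f)\alpha_y(g)\|_2^2=\nu_{x,y}(|f|^2\ot|g|^2)$, it follows that
\begin{equation}\label{orth}
\alpha_x(f)\alpha_y(g)=0\quad\text{if }d(x,y)<\dist(\supp f,\supp g).
\end{equation}
Let $\sigma,\sigma'$ be $r$-close and let $t=\dist(\supp f,\supp g)>r$. Take a $\delta$-partition with $2\delta<t-r$. Every term of
\[\sum_{j,k}\sigma(e_j)\sigma'(e_k)\ot\alpha_{x_j}(f)\alpha_{x_k}(g)\]
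vanishes, by \eqref{orth} if $d(x_j,x_k)<t$ and by $r$-closeness otherwise. As $\delta\to0$ the sum converges to $(\sigma\ot\id)\alpha(f)\cdot(\sigma'\ot\id)\alpha(g)$. Hence $(\sigma\ot\id)\alpha$ and $(\sigma'\ot\id)\alpha$ are $r$-close. Applying \eqref{Kd} to this pair gives (iii).

(iii)$\Longrightarrow$(iv) If $f$ is real and $1$-Lipschitz, then $\alpha(f)\in K^d(C_r(\QG))$ by Lemma \ref{Kdlem}. So $\alpha(f)$ is $1$-Lipschitz.

(iv)$\Longrightarrow$(ii) For a $\delta$-partition we have $d\leq\delta+\sum_je_j\ot d_{x_j}$ and $\sum_je_jd_{x_j}\leq\delta$. By (iv), $\alpha_y(d_{x_j})\leq\alpha_x(d_{x_j})+d(x,y)$. As $h$ is a trace and $\alpha_x(e_j)\geq0$, we get
\[\Phi(d)(x,y)\leq\delta+\sum_jh\big(\alpha_x(e_j)\alpha_y(d_{x_j})\big)\leq\delta+d(x,y)+\sum_jh\big(\alpha_x(e_jd_{x_j})\big)\leq d(x,y)+2\delta.\]
Thus $\Phi(d)\leq d$, and \eqref{eqint} gives (ii).
\end{proof}

\begin{tw}
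Every compact metric space $(X,d)$ has a quantum isometry group: the category of isometric compact quantum group actions on $C(X)$ has a final object. It is also final among the Lipschitz contractive actions. Moreover, some probability measure of full support on $X$ is invariant under all these actions.
\end{tw}

\begin{proof}
By Theorem \ref{equiv} both categories coincide with $\cat_{\{K^d\}}$, which has a final object by Lemma \ref{Kdlem} and Theorem \ref{main}(i). An invariant measure of full support for the final object is invariant for every action which factors through it.
\end{proof}

\end{document}
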